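# An area–dinv involution for paths under any line, and the chain conjectures for $q,t$-Catalan polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit involution that exchanges area and dinv on the lattice paths, labelled or not, under an arbitrary line. This proves bijectively the joint symmetry of all higher and rational-slope $q,t$-Catalan polynomials and of their parking function analogues. We then prove the chain conjecture of Lee, Li and Loehr for all $m$ and $n$, Hawkes's conjectured formula for the rational $q,t$-Catalan polynomial, and the global chain conjecture of Han, Lee, Li and Loehr for every deficit.

## 1. Introduction

### 1.1 Paths under a line

Fix an irrational $p>0$ and a real $s\ge0$. Put
$$\ell=\lfloor s/p\rfloor,\qquad \tau_i=\lfloor s-pi\rfloor\quad(0\le i\le \ell),\qquad \tau_{\ell+1}=0 .$$
The partition $\tau=(\tau_1,\dots,\tau_\ell)$ consists of the cells $(i,j)\in\mathbb Z_{>0}^2$ with $pi+j\le s$. A cell $(i,j)$ of a partition $\lambda$ has arm $\lambda_i-j$ and leg $\lambda'_j-i$. For $\lambda\subseteq\tau$ put
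$$\operatorname{area}(\lambda)=|\tau|-|\lambda|,\qquad 
\operatorname{dinv}(\lambda)=\#\Big\{\text{cells of }\lambda:\ \frac{\rm arm}{{\rm leg}+1}<p<\frac{{\rm arm}+1}{\rm leg}\Big\}.$$

Take $p=K/n+\varepsilon$ and $s=pn$ with $\varepsilon>0$ small. This gives the $K\times n$ Dyck paths with the statistic $h^+_{K/n}$ of [LW], for arbitrary positive integers $K,n$. For $K=mn$ these paths correspond to the $m$-Dyck words $\gamma_i=mi-\lambda_{n-i}$ $(0\le i<n)$, and dinv is the statistic $\operatorname{dinv}_m$ (see [HHLRU, Lemma 6.3.3] and [LLL1, §6]). In that case $\sum_\lambda q^{\operatorname{area}}t^{\operatorname{dinv}}$ is the higher $q,t$-Catalan polynomial $C_n^{(m)}(q,t)$.

Set $\lambda_0=\tau_0$ and $\lambda_{\ell+1}=0$. We view $\lambda$ as the south-east path whose $i$-th *run* goes south from $(i,\lambda_i)$ to $(i,\lambda_{i+1})$, for $0\le i\le\ell$. The *level* of a point $(i,j)$ is $s-pi-j$. Each south step covers a unit interval of levels. Two south steps *attack* if the interiors of these intervals meet.

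Fix labels $1,\dots,r$, and declare each one either *weak* or *strict*. A *labelled path* $\pi$ is a path $\lambda$ with a label on each south step, such that the labels weakly increase along each run and no strict label is repeated in a run. Put $\operatorname{area}(\pi)=\operatorname{area}(\lambda)$ and
$$\operatorname{dinv}(\pi)=\operatorname{dinv}(\lambda)-\operatorname{inv}(\pi).$$
Here $\operatorname{inv}(\pi)$ counts the attacking pairs in which the step of lower level has the larger label, or both steps have the same strict label.

A single weak label gives unlabelled paths. Strict labels give word parking functions with their usual dinv [HHLRU, BHMPS]. The classical parking functions arise for $p=1-\varepsilon$, $s=n$ and distinct labels.

### 1.2 Previous work

Lee, Li and Loehr [LLL1] proved for $n\le4$ that $C_n^{(m)}$ equals the Garsia–Haiman formula. They also proved its joint symmetry bijectively for $n\le 4$, including rational slopes. Height 3 had been treated by Gorsky and Mazin [GoM].

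The algebraic identity is now known for all $m,n$ by Mellit [M], following Carlsson and Mellit [CM]. Blasiak, Haiman, Morse, Pun and Seelinger [BHMPS] extended it to every line. So joint symmetry is known as an identity of polynomials in the whole setting of §1.1.

The best combinatorial results I know are the following.

- For classical Dyck paths ($m=1$), bijections exchanging area and dinv were recently constructed by Hawkes [H2] and by Baek, Hwang, La and Yang [BHLY]. The latter also allows marked valleys. Both use the Garsia–Milne involution principle.
- For general $m$, the chain conjecture of [LLL1, §3.1] was proved there for $n\le4$ and checked for $n=5$, $m\le10$. Hawkes [H1] constructed such chains for the terms of deficit $|\lambda|-\operatorname{dinv}(\lambda)$ at most 20. He also conjectured a symmetric formula for all coprime rectangles.
- For general lines, Le Mogne and Pons [LP] treated partitions $\tau$ with two parts.
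- The global chain conjecture [HLLL, Conjecture 2.2] is a version of [LLL2, Conjecture 6.9]. Its chains were constructed for deficit at most 9 in [LLL2], for deficit at most 11 in [HLLL], and for further special families in [LLL2, HLLL2].

### 1.3 New results

**Theorem A.** *For all $p,s$ and every choice of weak and strict labels, the construction of §§2–5 gives an involution $J$ on labelled paths that preserves the multiset of labels and exchanges area and dinv.*

This removes the restriction $n\le4$ of [LLL1] and the restriction to slope one of [H2, BHLY]. It also covers parking functions.

For $\tau\neq\emptyset$, let $W$ be the set of partitions contained in $\tau$. Let $T\subseteq W$ consist of those containing the cell of $\tau$ with largest $pi+j$.

**Theorem B.** *There are an explicit subset $I\subseteq W$, an explicit bijection $T\to I$ exchanging area and dinv, and an explicit bijection $f:W\setminus T\to W\setminus I$ that lowers area by 1 and raises dinv by 1. Moreover,*
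$$\sum_{\lambda\in W}q^{\operatorname{area}\lambda}t^{\operatorname{dinv}\lambda}
=\sum_{\lambda\in T}\frac{q^{\operatorname{dinv}\lambda+1}t^{\operatorname{area}\lambda}-q^{\operatorname{area}\lambda}t^{\operatorname{dinv}\lambda+1}}{q-t}.\tag{1}$$
*In particular, the chain conjecture of [LLL1] holds for all $m,n$, and [H1, Conjecture 1] holds for all coprime rectangles.*

**Theorem C.** *The global chain conjecture [HLLL, Conjecture 2.2], restated in §7, holds for every deficit.*

Like the maps of [H2, BHLY], $J$ uses the involution principle, and I claim no good bound on its running time. Its construction is self-contained and does not assume joint symmetry. The existence statements in Theorems B and C need only the symmetry of generating functions, so they also follow by combining §§6–7 with [BHMPS]. The new idea in those sections is to use every shape obtained by translating the line.

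**Method and credit.** We regard the runs of a path as moving particles and erase them one at a time. What remains is a signed set that is visibly symmetric in $q$ and $t$. Its generating function is a form of the constant term formula of [BHMPS]; see also [GN]. The argument was suggested by the use of nonsymmetric Hall–Littlewood polynomials in [BHMPS]: our matrix $B$ plays the role of a branching rule, and Lemma 7 replaces their Cauchy identity. The step operators are analogous to Lam's ribbon Schur operators [L], and Lemma 6 is a Yang–Baxter "train" argument.

## 2. Signed sets

We use the formalism of [GaM, FK]. A *signed set* is a set in which each element carries a sign and a Laurent monomial in $q$, $t$ and auxiliary variables. The *degree* of an element is its exponent vector in the auxiliary variables.

Sums are disjoint unions and products are Cartesian products. The expression $1-w$ denotes a two-element set, and $1/(1-w)$ denotes $\{1,w,w^2,\dots\}$. The operation $[z^b]$ keeps the elements with $z$-exponent $b$ and removes that power of $z$.

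A *sijection* $X\simeq Y$ is a perfect matching of $X\sqcup Y$ in which matched elements have the same monomial. They must have opposite signs if they lie in the same set, and equal signs otherwise. For example, cancelling equal powers gives $(1-w)\cdot\frac1{1-w}\simeq1$.

Sijections pass to sums, to products with a fixed set, to coefficients, and to substitutions of signed monomials for variables. If $Y$ has finitely many elements of each degree, then sijections $X\simeq Y$ and $Y\simeq Z$ compose: follow the two matchings alternately until leaving $Y$. For matrices of signed sets, $\simeq$ is meant entrywise. **Every $\simeq$ below denotes a specified matching.**

**Lemma 1.** *Let $\varphi:P\simeq S$, where both sets are finite in each degree and every element of $P$ is positive. Let $\sigma$ be an involution of $S$ that preserves sign and degree and exchanges the exponents of $q$ and $t$. Starting from $\pi\in P$, apply $\varphi,\sigma,\varphi,\sigma,\dots$ until an element $J(\pi)$ of $P$ is reached. Then $J$ is a degree-preserving involution of $P$ that exchanges the exponents of $q$ and $t$.*

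*Proof.* Extend $\sigma$ by the identity on $P$. Then $\sigma\varphi$ permutes the finitely many elements of each degree, so the process returns to $P$. Reading the process backwards gives $J^2=\mathrm{id}$.

The first element reached in $S$ is positive. Each application of $\varphi$ within $S$ reverses the sign, and only positive elements of $S$ are matched with elements of $P$. Hence $\sigma$ is applied an odd number of times. ∎

## 3. Particles

A *configuration* is a tuple $x=(x_0,\dots,x_k)$, possibly empty, of real numbers that are pairwise incongruent modulo 1. We call $x_i$ the position of particle $i$. A pair $i<j$ is *ascending* if $x_i<x_j$.

A *step* moves one particle by $+1$ or $-1$. **A sequence of steps receives a factor $t$ each time a pair becomes ascending.**

Consider two steps in the same direction. One is *ahead* of the other if its unit interval lies further in that direction. They *attack* if the interiors of their intervals meet.

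Suppose $y$ is obtained from $x$ by steps in one direction. The set of steps is determined by $x$ and $y$. Let $d(x,y)$ be the number of factors $t$ when these steps are performed from rear to front.

**Lemma 2.** *Any possible order of these steps has weight $t^{d(x,y)-\mathrm{inv}}$, where* inv *counts the attacking pairs in which the step ahead is performed first.*

*Proof.* Consider two consecutive steps of different particles. Their order does not affect which third particles they pass. If they do not attack, neither particle passes the other in either order. If they attack and the step ahead goes first, again neither passes the other. In the opposite order each passes the other once, which gives exactly one factor $t$.

Any order can be sorted by interchanging consecutive steps of which the first is ahead. Such steps belong to different particles. ∎

We now define matrices indexed by configurations. Rows are initial configurations, so products are read in time order.

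- $H_\pm(u)$ performs any number of steps in direction $\pm$, from rear to front, with an extra factor $u$ per step.
- $E_\pm(u)$ performs any number of steps in direction $\pm$, from front to rear, with an extra factor $-u$ per step.

Each entry has at most one term. In $E_\pm$ each particle moves at most once, and two moving particles never pass each other. We use the same symbols for any number of particles. We also define the scalars
$$E_\pm(u)[z]=1-uz^{\pm1},\qquad H_\pm(u)[z]=\frac1{1-uz^{\pm1}},$$
and extend the notation $G[z]$ multiplicatively to words $G$ in these matrices.

### 3.1 Paths as histories

Let $L_i=s-pi+\mathbb Z$. These classes are distinct because $p$ is irrational. Put
$$\alpha=s-\tau_0\in[0,1),\qquad \beta=s-p\ell\in[0,p),$$
$$A_k=\{(x_1,\dots,x_k):x_i\in L_i,\ x_i\ge0\},\qquad |x|=\sum_i\lfloor x_i\rfloor .$$
Write $x+p$ for the result of adding $p$ to every coordinate. Let $F=M_1\cdots M_r$, where $M_a=H_+(u_a)$ if the label $a$ is weak and $M_a=E_+(-u_a)$ if it is strict.

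**Lemma 3.** *The set of labelled paths, with weights $q^{\operatorname{area}}t^{\operatorname{dinv}}\prod_{\text{south steps}} u_{\rm label}$, is*
$$P=\sum_{x\in A_\ell}q^{|x|}\,F\big((\alpha,x),(x+p,\beta)\big).$$

*Proof.* Run $i$ goes from level $\alpha_i=s-pi-\lambda_i$ to level $\beta_i=s-pi-\lambda_{i+1}$. We have $\alpha_0=\alpha$, $\beta_\ell=\beta$ and $\beta_{i-1}=\alpha_i+p$.

Put $x_i=\alpha_i$ and let particle $i$ perform run $i$, taking its steps labelled $a$ in the factor $M_a$. The condition $x_i\ge0$ says $\lambda_i\le\tau_i$, and upward motion says $\lambda_i\ge\lambda_{i+1}$. This is a bijection, and $|x|=\operatorname{area}(\lambda)$. The number inv of Lemma 2 equals $\operatorname{inv}(\pi)$. It remains to show that the rear-to-front order gives $\operatorname{dinv}(\lambda)$ factors $t$.

In that order, consider a step $[y,y+1]$ of particle $j$. At that moment particle $i$ lies in $(y,y+1)$ exactly when $\alpha_i<y+1$ and $\beta_i>y$. So the number of factors $t$ from this step is
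$$\#\{0\le i<j:\ \alpha_i<y+1,\ \beta_i>y\}.\tag{2}$$

Suppose the corresponding south step starts at $(j,c)$. The cells of $\lambda$ at height $c$ are $(i,c)$ for $1\le i\le j$, and they satisfy ${\rm arm}-p\cdot{\rm leg}=y-\alpha_i$. So their contribution to dinv is
$$\#\{1\le i\le j:\ \alpha_i<y+1,\ \beta_{i-1}>y\}.\tag{3}$$

In each of (2) and (3), the two inequalities cannot both fail. The indicator of their conjunction is therefore the sum of their indicators minus 1. It follows that (3) minus (2) equals $\chi(\alpha_j<y+1)-\chi(\alpha_0<y+1)$. This is zero, because $0\le\alpha_j\le y$ and $\alpha_0<1$. ∎

### 3.2 Two cancellations

**Lemma 4.** $E_\pm(u)H_\pm(u)\simeq\mathbf 1\simeq H_\pm(u)E_\pm(u)$, *where $\mathbf 1$ is the identity matrix.*

*Proof.* In a term of $EH$ with at least one step, the rearmost step is either the last step of $E$ or the first step of $H$. Transfer it to the other factor. The sequence of steps is unchanged and the sign is reversed. For $HE$, use the frontmost step. ∎

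Put
$$Q(z)=E_-(tz)H_-(z),\qquad \bar Q(z)=E_-(z)H_-(tz).$$
Two applications of Lemma 4 give $Q(z)\bar Q(z)\simeq\mathbf 1$, and likewise $\bar Q(z)Q(z)\simeq\mathbf 1$.

**Lemma 5.** *Let $y$ be obtained from $x$ by downward steps. If the intervals $[y_i,x_i]$ of the moving particles are pairwise disjoint, then*
$$Q(z)(x,y)=\prod_{i\ \rm moving}(1-t)\,z^{x_i-y_i}\,t^{\#\{j>i:\ y_i<x_j<x_i\}}.\tag{4}$$
*Otherwise $Q(z)(x,y)\simeq\emptyset$.*

*Proof.* A term is specified by an arbitrary subset $V$ of the moving particles, namely those whose first step belongs to the factor $E_-$. In an attacking pair, the lower step is performed first exactly when it belongs to $E_-$. The first step of particle $i$ attacks $n_i=\#\{j:y_j<x_i<x_j\}$ higher steps. By Lemma 2, the term has weight
$$z^{\sum_i(x_i-y_i)}\,t^{d(x,y)}\prod_{i\in V}(-t^{1-n_i}).$$
If the intervals are disjoint, then $n_i=0$ for every moving $i$, and only stationary particles are passed. This gives (4).

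Otherwise choose the moving particle $i$ with $n_i\ge1$ and $x_i$ largest. If two other intervals contained $x_i$, the lower of their upper endpoints would lie inside the other interval, contradicting the choice of $i$. Thus $n_i=1$. Toggling the membership of $i$ in $V$ reverses the sign and preserves the monomial. ∎

## 4. Erasing a particle

Write a nonempty configuration as $(x,h)$, where $h$ is the position of its last particle. Define a matrix that erases this particle by
$$B(z)\big((x,h),y\big)=\begin{cases}z^{\lfloor h\rfloor}\,Q(z)(x,y)&\text{if }y_i>h\text{ whenever }y_i\ne x_i,\\ \emptyset&\text{otherwise.}\end{cases}$$

**Lemma 6.** *For every word $G$ in the matrices $E_\pm,H_\pm$,*
$$G\,B(z)\simeq G[z]\,B(z)\,G .$$

*Proof.* Give each factor its own variable and move $B=B(z)$ past one factor at a time. It suffices to treat $E=E_\pm(u)$, because for $H=H_\pm(u)$ Lemma 4 then gives
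$$HB\simeq H[z]\,H\,(E[z]\,B\,E)\,H\simeq H[z]\,H\,E\,B\,H\simeq H[z]\,B\,H.$$
Call the last particle, of index $k$, the *slider*. For $k=0$ the claim is immediate, so assume $k\ge1$.

*Step 1: factoring $B$.* As $\delta$ increases from 0, the number $h+\delta$ is congruent modulo 1 to some $x_j$ at a discrete set of critical values. These values depend only on the classes of the particles modulo 1, and each involves a single $j$. Let $\delta_0=0$, and let $\delta_1<\delta_2<\cdots$ be the midpoints between consecutive critical values.

Define a matrix $R_e$ on configurations whose slider lies in $h+\delta_{e-1}+\mathbb Z$. The slider rises continuously by $\delta_e-\delta_{e-1}$. On the way it reaches exactly one point $c$ that is congruent to some $x_j$. There are two possibilities.

- Nothing else happens. This has weight 1.
- If $x_j>c$, the slider and particle $j$ may exchange positions at that instant. This has weight $(1-t)\,t^{\#\{i:\ j<i<k,\ c<x_i<x_j\}}$.

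In a term of $R_1\cdots R_e$, the slider jumps over disjoint intervals $[y_j,x_j]$ lying above $h$, and it ends at $h+\delta_e+\sum_j(x_j-y_j)$. If $h+\delta_e>\max_i x_i$, every such family of intervals occurs, and its weight is (4) without the powers of $z$.

Let $D_e$ delete a slider at position $h'$ with weight $z^{\lfloor h'-\delta_e\rfloor}$. Lemma 5 now gives
$$B\simeq R_1\cdots R_eD_e\quad\text{in each row }(x,h)\text{ with }h+\delta_e>\max_i x_i .\tag{5}$$

*Step 2: $ER_e\simeq R_eE$.* Fix the initial and final configurations, and let $j$ be the particle involved in $R_e$. The moves of the particles other than $j,k$ are then determined. So are the factors $t$ from pairs of such particles, and the power of $-u$.

We claim that the factors $t$ arising between a third particle $i$ and the particles $j,k$ are also determined. Let $\kappa$ be the absolute value of the change in the number of the particles $j,k$ lying below $i$. Let $\Delta$ be the change in the number of ascending pairs among $\{i,j\}$ and $\{i,k\}$.

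The factor $R_e$ does not change how many of $j,k$ lie below $i$. It raises the number of those ascending pairs by 2 if an exchange occurs and $i$ is counted in its weight. Otherwise it leaves that number unchanged. In the factor $E$, all crossings with $i$ go the same way, so exactly $\kappa$ of the two pairs change order. Each of them either becomes ascending, with a factor $t$, or ceases to be ascending. Altogether $i$ contributes $t^{(\kappa+\Delta)/2}$. This proves the claim.

We may therefore ignore all particles except $j,k$, and regard the rise as infinitesimal. After a translation, write a state as $(a,b)\in\mathbb Z^2$. Here particle $j$ is at $b$, and the slider is just below $a$ before $R_e$ and just above $a$ afterwards. Then
$$R_e:\ (a,b)\mapsto(a,b)+\chi(a<b)\,(1-t)\,(b,a).$$
Terms in which neither particle steps, or both step, correspond directly, since $R_e$ commutes with translation by $(1,1)$. A single upward step acts by
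$$(a,b)\mapsto t^{\eta}\,(a+1,b)+(a,b+1),$$
where $\eta=\chi(a=b)$ before $R_e$ and $\eta=\chi(a+1=b)$ after it. The terms are as follows.

| case | step, then $R_e$ | $R_e$, then step |
|---|---|---|
| $a>b$ | $(a+1,b)+(a,b+1)$ | the same |
| $a=b$ | $\big(t+(1-t)\big)(a+1,a)+(a,a+1)$ | $(a+1,a)+(a,a+1)$ |
| $a+1=b$ | $(b,b)+(a,b+1)+(1-t)(b+1,a)$ | $\big(t+(1-t)\big)(b,b)+(a,b+1)+(1-t)(b+1,a)$ |
| $a+1<b$ | $(a+1,b)+(a,b+1)+(1-t)\big((b,a+1)+(b+1,a)\big)$ | the same |

In each occurrence of $t+(1-t)$, match $t$ with $-t$. Match every remaining term with the identical term on the other side. The rule for a single downward step is the upward rule followed by translation by $(-1,-1)$, so the same table covers $E_-$.

*Step 3.* Fix a row $(x,h)$, and take the least $e$ with $h+\delta_e>1+\max_i x_i$. Then (5) applies to this row and to every row reached from it by $E$.

After $R_1\cdots R_e$, the slider is more than 1 above all other particles, so it takes part in no crossing in $E$. It either stays or steps, and therefore $ED_e=(1-uz^{\pm1})D_eE$ in these rows. Hence, in the row $(x,h)$,
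$$EB\simeq ER_1\cdots R_eD_e\simeq R_1\cdots R_eED_e=E[z]\,R_1\cdots R_eD_eE\simeq E[z]\,BE.\qquad∎$$

The next lemma recovers the position of the erased particle from the exponent of $z$.

**Lemma 7.** *Let $c\equiv h\pmod 1$ and $b=\lfloor c\rfloor$.*

*(a) If every $y_i>c$, then*
$$[z^b]\,\big(B(z)\bar Q(z)\big)\big((x,h),y\big)\simeq\mathbf 1\big((x,h),(y,c)\big).$$

*(b) If every $y_i>c-1$, then*
$$[z^b]\,\frac{\big(B(z)\bar Q(z)Q(\zeta)\big)\big((x,h),y\big)}{1-\zeta/z}\simeq
\begin{cases}\zeta^{-b}B(\zeta)\big((x,h),y\big)&\text{if }h\ge c,\\ \emptyset&\text{if }h<c.\end{cases}$$

*Proof.* All steps here go downward. If every $y_i>h$, the restriction in the definition of $B$ therefore holds automatically. In that case we may replace $B(z)\bar Q(z)$ by $z^{\lfloor h\rfloor}Q(z)\bar Q(z)\simeq z^{\lfloor h\rfloor}\mathbf 1$. This proves (a) for $h\le c$. It also proves (b) for $h\le c-1$, because all remaining exponents of $z$ are less than $b$.

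In general, every term of $B(z)\bar Q(z)$ in the row $(x,h)$ has $z$-exponent at least $\lfloor h\rfloor$. So both sides of (a) are empty for $h>c$.

Finally, $[z^b]\,z^n/(1-\zeta/z)=\zeta^{n-b}$ for $n\ge b$. For $h\ge c$, the left side of (b) is thus the corresponding entry of $\zeta^{-b}B(\zeta)\bar Q(\zeta)Q(\zeta)\simeq\zeta^{-b}B(\zeta)$. ∎

## 5. Proof of Theorem A

Put $b_i=\tau_i-\tau_{i+1}$ for $0\le i\le\ell$. Then $\lfloor\beta\rfloor=b_\ell$, and $\lfloor h+p\rfloor=\lfloor h\rfloor+b_{k-1}$ for $h\in L_k$ and $1\le k\le\ell$. Define the signed set
$$S=[z_0^{b_0}\cdots z_\ell^{b_\ell}]\ \prod_{i=0}^{\ell}F[z_i]\ \prod_{i<j}\frac{1-z_j/z_i}{(1-qz_j/z_i)(1-tz_j/z_i)}\ \prod_{i+1<j}(1-qt\,z_j/z_i).\tag{6}$$
Let $\sigma$ exchange, for every $i<j$, the exponents chosen from the two geometric series in $qz_j/z_i$ and $tz_j/z_i$. This involution satisfies the hypotheses of Lemma 1. By Lemmas 1 and 3, it remains to construct a sijection $P\simeq S$.

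Define words $G_k$ and signed sets $Z_k$, for $0\le k\le\ell$, by
$$G_\ell=F\,\bar Q(z_\ell),\qquad G_{k-1}=G_k\,\bar Q(z_{k-1})\,Q(qz_k),$$
$$Z_k=\sum_{x\in A_k}q^{|x|}\,\big(B(z_k)G_k\big)\big((\alpha,x),\,x+p\big).$$

**The first erasure.** For $x\in A_\ell$, every coordinate of $x+p$ exceeds $\beta$. Lemma 7(a) with $c=\beta$, followed by Lemma 6, gives
$$P\simeq[z_\ell^{b_\ell}]\sum_{x\in A_\ell}q^{|x|}\big(F\,B(z_\ell)\bar Q(z_\ell)\big)\big((\alpha,x),x+p\big)\simeq[z_\ell^{b_\ell}]\,F[z_\ell]\,Z_\ell.\tag{7}$$

**The inductive step.** For $1\le k\le\ell$ we construct
$$Z_k\simeq[z_{k-1}^{b_{k-1}}]\ \frac{G_k[z_{k-1}]}{1-qz_k/z_{k-1}}\ Z_{k-1}.\tag{8}$$

Consider the factor $B(z_k)$ in a term of $Z_k$. Every particle that moves ends above $x_k\ge0$. Since $\alpha<1$, particle 0 does not move. So this factor leads from $(\alpha,x)$ to $(\alpha,v)$ for some $v\in A_{k-1}$, and its $z_k$-exponent is $|x|-|v|$.

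Particle 0 causes no factor $t$ here, because a downward step of particle $i$ cannot make the pair $0<i$ ascending. We may therefore delete particle 0 and translate all positions by $p$. This gives the termwise identity
$$q^{|x|}B(z_k)\big((\alpha,x),(\alpha,v)\big)=q^{|v|}(qz_k)^{-b_{k-1}}B(qz_k)(x+p,\,v+p).$$
Put $w=x+p$ and write the two matrix entries in the opposite order. We obtain
$$Z_k=\sum_{v\in A_{k-1}}q^{|v|}\sum_{w}G_k\big((\alpha,v),w\big)\,(qz_k)^{-b_{k-1}}B(qz_k)(w,\,v+p),$$
where $w$ runs over the elements of $L_0\times\dots\times L_{k-1}$ with all coordinates at least $p$.

The matrix $B$ moves particles only downward, and all coordinates of $v+p$ are at least $p$. So only the condition $w_{k-1}\ge p$ is a restriction. It says that $w_{k-1}\ge c$, where $c$ is the element of $L_{k-1}$ in $[p,p+1)$. We have $\lfloor c\rfloor=b_{k-1}$, and all coordinates of $v+p$ exceed $c-1$. Lemma 7(b) with $\zeta=qz_k$ therefore gives
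$$Z_k\simeq[z_{k-1}^{b_{k-1}}]\sum_{v\in A_{k-1}}q^{|v|}\,
\frac{\big(G_k\,B(z_{k-1})\,\bar Q(z_{k-1})\,Q(qz_k)\big)\big((\alpha,v),v+p\big)}{1-qz_k/z_{k-1}}.$$
Moving $B(z_{k-1})$ past $G_k$ by Lemma 6 yields (8).

**Conclusion.** We have $Z_0=z_0^{\lfloor\alpha\rfloor}=1$. For $0\le i<\ell$,
$$G_{i+1}[z_i]=F[z_i]\prod_{j>i}\frac{1-z_j/z_i}{1-tz_j/z_i}\prod_{j>i+1}\frac{1-qtz_j/z_i}{1-qz_j/z_i}.$$
So composing (7) with (8) for $k=\ell,\dots,1$ leads exactly to the set (6).

It remains to check that the sets in these compositions are finite in each degree. An element consists of terms of scalar factors, together with a history from some $(\alpha,x)$ to $x+p$ in which one particle is erased.

The degree in the $u_a$ bounds the number of upward steps, say by $U$, and it bounds the terms taken from the factors $F[z_i]$. Particle $i-1$ ends at $x_i+p$, so $0\le x_i\le x_{i-1}+U$, where $x_0=\alpha$. This leaves finitely many $x$ and finitely many motions of the surviving particles.

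The remaining choices are downward steps of the particle to be erased and terms of the other scalar factors. Each contributes ratios $z_j/z_i$ with $i<j$. A given monomial is a product of such ratios in only finitely many ways. This proves finiteness and completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Fix $p$, and number the cells of $\mathbb Z_{>0}^2$ in increasing order of $pi+j$. For each $N\ge0$, the first $N$ cells form the partition $\tau$ attached to some $s$. Indeed, take $s=pi+j$ for the $N$-th cell, or $s=0$ if $N=0$.

Let $W_N$ be the set of partitions contained in this shape, with area $N-|\lambda|$. Let $C_N(q,t)$ be its generating function, and let $J_N$ be its involution from Theorem A. The statistic dinv does not depend on $N$.

For $N=|\tau|$ we have $W=W_N$ and $W\setminus T=W_{N-1}$. Define
$$I=J_N(T),\qquad f=J_N\circ J_{N-1}.$$
Then $J_N:T\to I$ exchanges the two statistics, and $f$ is a bijection from $W\setminus T$ to $W\setminus I$.

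Suppose $\lambda\in W_{N-1}$ has $(\operatorname{area},\operatorname{dinv})=(a,d)$ in $W_N$. In $W_{N-1}$ its statistics are $(a-1,d)$, and $J_{N-1}$ changes them to $(d,a-1)$. In $W_N$ these become $(d+1,a-1)$, and $J_N$ changes them to $(a-1,d+1)$, as required.

Let $C_T$ be the generating function of $T$. Then $C_N=qC_{N-1}+C_T(q,t)$. Since $C_N$ and $C_{N-1}$ are symmetric, also $C_N=tC_{N-1}+C_T(t,q)$. Eliminating $C_{N-1}$ gives
$$(q-t)\,C_N=q\,C_T(t,q)-t\,C_T(q,t),$$
which is (1).

For $m$-Dyck words of length $n\ge2$, take $p=m+\varepsilon$. The last cell of $\tau$ is $(n-1,m)$, so $T=\{\gamma:\gamma_1=0\}$. The chain conjecture of [LLL1] asks, for this $T$, for a set $I$ and a bijection $f$ as above with $C_T(q,t)=C_I(t,q)$. We have constructed both.

For coprime $K,n\ge2$, take $p=K/n+\varepsilon$. Then $T$ consists of the paths through the interior lattice point nearest the diagonal. These are Hawkes's *maximal* paths. A path with statistics $(a,d)$ contributes to the right side of (1) the quantity
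$$\sum_{i=a}^{d}q^it^{a+d-i}\quad\text{if }a\le d,\qquad\qquad-\sum_{i=d+1}^{a-1}q^it^{a+d-i}\quad\text{if }a>d.$$
So (1) is exactly [H1, Conjecture 1]. If $n=1$ or $K=1$, there is a single path and the statements are trivial. ∎

## 7. Proof of Theorem C

### 7.1 The statement

In this section $\operatorname{dinv}(\lambda)$ counts the cells with ${\rm arm}-{\rm leg}\in\{0,1\}$, and the *deficit* of $\lambda$ is $|\lambda|-\operatorname{dinv}(\lambda)$. Number the cells by increasing $i+j$, breaking ties by increasing $i$, and define $W_N$ and $C_N$ as in §6. For each $N$ this is the case $p=1+\varepsilon$ with $\varepsilon$ small enough, so $C_N$ is symmetric. For $N=\binom n2$, the set $W_N$ consists of the classical Dyck partitions of order $n$.

If $\lambda$ has length $l$ and $\lambda_1\le l+2$, put
$$\nu(\lambda)=(l+1,\lambda_1-1,\dots,\lambda_l-1).$$
Let $\mu$ be a nonempty partition with $n_i$ parts equal to $i$. Let $\mathrm{TI}(\mu)$ be the partition whose Dyck word is $(0,0,1^{n_1},0,1^{n_2},\dots,0,1^{n_{\mu_1}})$, and let $\mathrm{TI}(\emptyset)=\emptyset$. We use three published facts.

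1. The map $\nu$ is injective, raises dinv by 1, and preserves the deficit ([LLL2, Lemma 2.3], [HLLL, §2.3]).
2. All iterates $\nu^i(\mathrm{TI}(\mu))$, $i\ge0$, are defined and have deficit $|\mu|$. The sets $\mathrm{tail}(\mu)$ of these iterates are pairwise disjoint ([LLL2, Lemmas 6.7–6.8], [HLLL, §2.3]).
3. On the partitions of any fixed size, dinv and the largest part have the same distribution [LW].

**Theorem C (full statement).** *There are a decomposition of the set of all partitions into disjoint sets $\mathcal C_\mu$, indexed by partitions $\mu$, and a size-preserving involution $\mu\mapsto\mu^*$, with the following properties.*

*(i) Every element of $\mathcal C_\mu$ has deficit $|\mu|$. The set $\mathcal C_\mu$ consists of exactly one element of each dinv $d\ge\operatorname{length}(\mu^*)$.*

*(ii) $\mathcal C_\mu$ contains $\mathrm{tail}(\mu)$ and is closed under $\nu$ wherever $\nu$ is defined.*

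*(iii) For every $N\ge0$,*
$$\sum_{\lambda\in\mathcal C_\mu\cap W_N}q^{N-|\lambda|}t^{\operatorname{dinv}\lambda}=\sum_{\lambda\in\mathcal C_{\mu^*}\cap W_N}t^{N-|\lambda|}q^{\operatorname{dinv}\lambda}.$$

Conjecture 2.2 of [HLLL] is this statement with (iii) required only for $N=\binom n2$.

### 7.2 The proof

Let $N(\lambda)$ be the largest number of a cell of $\lambda$, with $N(\emptyset)=0$. Put $a(\lambda)=N(\lambda)-|\lambda|\ge0$.

The map $\nu$ sends the cell $(i,j)$ to $(i+1,j-1)$ if $j\ge2$, sends $(i,1)$ to $(1,i+1)$, and adds the cell $(1,1)$. Thus it raises the number of every cell by 1 and adds cell number 1. Hence $a(\nu\lambda)=a(\lambda)$.

If $\mu\neq\emptyset$, the Dyck word of $\mathrm{TI}(\mu)$ begins with $0,0$, so $\mathrm{TI}(\mu)$ contains the last cell of its staircase. Therefore $a(\mathrm{TI}(\mu))$ is the area of this word, which is $\operatorname{length}(\mu)$. This equality also holds for $\mu=\emptyset$.

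**A balanced graph.** Fix a deficit $k$. Let $g(a,d)$ count the partitions $\lambda$ of deficit $k$ with $\operatorname{dinv}(\lambda)=d$ and $a(\lambda)\le a$. It is zero if $a<0$ or $d<0$. For $a,d\ge0$ it is the coefficient of $q^at^d$ in $C_{a+d+k}$. Hence
$$g(a,d)=g(d,a).$$

Form a directed multigraph on $\mathbb Z_{\ge0}^2$. For each $\lambda$ of deficit $k$, with $a=a(\lambda)$ and $d=\operatorname{dinv}(\lambda)$, draw

- a vertical edge $\lambda$ from $(a,d)$ to $(a,d+1)$, and
- a horizontal edge $\bar\lambda$ from $(d+1,a)$ to $(d,a)$.

Let $\rho$ be reflection in the diagonal combined with reversal of all edges. It exchanges $\lambda$ and $\bar\lambda$.

There are $g(a,d)-g(a-1,d)$ edges from $(a,d)$ to $(a,d+1)$. By the symmetry of $g$, there are $g(a,d)-g(a,d-1)$ edges from $(a+1,d)$ to $(a,d)$. So the indegree and the outdegree of $(a,d)$ both equal $g(a,d)-g(a-1,d-1)$.

**Pairing the edges.** At each vertex we pair incoming edges with outgoing edges. First, whenever $\nu\lambda$ is defined, let $\lambda$ be followed by $\nu\lambda$, and let $\overline{\nu\lambda}$ be followed by $\bar\lambda$. By fact 1 and the identity $a(\nu\lambda)=a(\lambda)$, this is a valid partial pairing. It is invariant under $\rho$.

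At vertices above the diagonal, complete the pairing in any way, and transport it by $\rho$ to the vertices below the diagonal. At a diagonal vertex, $\rho$ exchanges the unpaired incoming edges with the unpaired outgoing edges, so pair each with its image. The complete pairing is invariant under $\rho$.

The edges now split into two-sided infinite paths, which $\rho$ permutes. Each path moves up and to the left within the quadrant. It therefore begins with a horizontal ray at some height $d_0$ and ends with a vertical ray at some abscissa $a_\infty$. Its vertical edges consist of exactly one partition of each dinv $d\ge d_0$. Applying $\rho$ exchanges $d_0$ and $a_\infty$.

**Indexing the paths.** By fact 3, for every $d\ge k$ the number of partitions with deficit $k$ and dinv $d$ equals the number of partitions of $k$. This is therefore the number of paths.

For $\mu\vdash k$, the set $\mathrm{tail}(\mu)$ lies in a single path and contains a partition of every sufficiently large dinv. By fact 2, different tails lie in different paths. So every path contains exactly one tail.

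Let $\mathcal C_\mu$ be the set of vertical edges of the path containing $\mathrm{tail}(\mu)$. Let $\mu^*$ be the index of the image of this path under $\rho$. Property (ii) holds by construction. The path of $\mu^*$ has $a_\infty=\operatorname{length}(\mu^*)$, so the path of $\mu$ has $d_0=\operatorname{length}(\mu^*)$. This proves (i).

Finally, let $a+d=N-k$ with $a,d\geq 0$. The coefficient of $q^at^d$ on the left side of (iii) is 1 if $\mathcal C_\mu$ has an element with dinv $d$ and $a(\lambda)\le a$, and is 0 otherwise. This condition says that the square $[a,a+1]\times[d,d+1]$ lies on the upper right side of the path of $\mu$. Equivalently, the square $[d,d+1]\times[a,a+1]$ lies on the upper right side of the path of $\mu^*$. That is the condition for $q^at^d$ to occur on the right side of (iii). ∎
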